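\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ic}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A finite criterion for Hilbert's twenty-first problem]
{A finite solvability criterion for Hilbert's twenty-first problem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Since the counterexamples of Bolibruch, the open part of Hilbert's twenty-first problem has been to tell which representations are the monodromy of a Fuchsian system with prescribed poles. Complete answers were known up to dimension four. We give a finite necessary and sufficient condition in every dimension. We prove that whenever a Fuchsian system exists, there is one whose exponents have real parts bounded by an explicit function of the dimension and the number of poles. Consequently, an algorithm decides whether a regular system with algebraic coefficients is equivalent to a Fuchsian system with no new singular points. Our bound is doubly exponential, and examples with three poles show that at least exponential growth in the dimension is unavoidable. The proof connects Riemann--Hilbert problems with different integer offsets by rational factors, and establishes a zero estimate for the determinants that govern these factors.
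\end{abstract}

\maketitle

\begin{itemize}
\item[] \footnotesize \textbf{2020 Mathematics Subject Classification:} 34M50, 34M03, 34M35, 34M56, 30E25.
\item[] \textbf{Keywords:} Riemann--Hilbert problems $\cdot$ Fuchsian systems $\cdot$ Schlesinger transformations $\cdot$ zero estimates
\end{itemize}

\tableofcontents

\section{Introduction}

The reconstruction of a linear differential system from its monodromy underlies the theory of isomonodromic deformations, the factorization of piecewise constant matrix functions, and the reduction of differential equations for Feynman integrals; see \cite{AB,JM,Lee} and the literature cited there.

Let $a_1,\dots,a_m\in\C$ be distinct. An $n\times n$ \emph{Fuchsian system} with these poles has the form
\begin{equation}\label{Fuchs}
\frac{dY}{dz}=\sum_{j=1}^m\frac{A_j}{z-a_j}\,Y,\qquad \sum_{j=1}^mA_j=0.
\end{equation}
The eigenvalues of $A_j$ are its \emph{exponents} at $a_j$. Hilbert's twenty-first problem asks for a system \eqref{Fuchs} whose monodromy is a given representation
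\[
\chi:\pi_1\big(\mathbb P^1\setminus\{a_1,\dots,a_m\}\big)\to GL_n(\C).
\]
When one exists we call $\chi$ \emph{realizable}. Plemelj \cite{Pl} proved that every $\chi$ is the monodromy of a \emph{regular} system $X'=A(z)X$. This means that $A$ is rational, the only singular points are the $a_j$, and the solutions have at most power growth there. The poles of $A$ need not be simple, and the question is whether a rational gauge transformation can make all of them simple at once. Bolibruch \cite{B90} discovered that this is sometimes impossible.

The purpose of this paper is to decide, for arbitrary $n$ and $m$, when it is possible. We first review what is known, separating the cases that are understood from the one that is not.

\subsection{Irreducible monodromy and small dimensions}

A representation is realizable if one of its local monodromy matrices is diagonalizable, or if $n\le2$, or if $m\le 2$; see \cite{AB}. Bolibruch \cite{B92} and Kostov \cite{Ko} proved that every irreducible representation is realizable. The exceptions were classified for $n=3$ by Bolibruch \cite{B90,AB} and for $n=4$ by Gladyshev \cite{Gl}.

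Already for $n=3$ the answer depends on the positions of the $a_j$, through the splitting type of a vector bundle. A general criterion therefore cannot involve the monodromy matrices alone. It is natural to look for one in terms of a regular system with the given monodromy, which is also the form in which the first counterexample was presented.

\subsection{Reducible monodromy in arbitrary dimension}\label{sec red}

Here two general conditions are available, both concerning logarithmic connections of degree zero with monodromy $\chi$. The existence of a semistable connection is necessary for realizability, and the existence of a stable one is sufficient \cite{B02}. V'yugin \cite{Vy} showed how these conditions can be tested.

If the first condition holds and the second fails, there may be infinitely many essentially different semistable connections, with unbounded exponents. One has to find out whether any of them lives on a trivial bundle. Corel and Compoint \cite{CC} gave effective procedures for searching through logarithmic connections, and Lee \cite{Lee} gave a reduction algorithm that leaves some degenerate cases aside. An unsuccessful search proves nothing without a bound on the exponents. The characterization of realizable representations is recorded as open in \cite{BMM} and \cite{CC}, and we know of neither a bound nor a decision procedure for general $n$. We shall provide both.

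\subsection{Background}\label{sec back}

From now on $n\ge2$ and $m\ge3$. Join the $a_j$ to a common finite point by otherwise disjoint simple polygonal arcs, and let $\Gamma$ be their union. For matrix functions on $\mathbb P^1\setminus\Gamma$, the representation $\chi$ is encoded by the matrices $M_j$ that correspond to one positive turn about $a_j$. Their product in a suitable order is $I$. Near $a_j$ we write $t=z-a_j$ and fix a branch of $\log t$ off $\Gamma$.

A \emph{frame} at $a_j$ is an invertible matrix $C_j$ for which $C_j^{-1}M_jC_j$ is upper triangular. Then
\[
C_j^{-1}M_jC_j=e^{2\pi\ic E_j}
\]
for a unique upper triangular $E_j$ whose diagonal entries satisfy $0\le\re\rho_{ji}<1$. The matrix $E_j$ is a polynomial in $C_j^{-1}M_jC_j$.

An \emph{offset} is an array $k=(k_{ji})\in\Z^{mn}$. We identify $k_j=(k_{j1},\dots,k_{jn})$ with a diagonal matrix, and $|k|$ denotes the maximum norm. A real array $y$ is \emph{dominant} if $y_{j1}\ge\dots\ge y_{jn}$ for every $j$. Given frames and an offset, consider the following problem \textbf{RH-$Y(k)$}.

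\begin{itemize}
\item \textbf{RH-$Y$1} \quad $Y$ is holomorphic and invertible in $\C\setminus\Gamma$, and it continues as such along every path in $\C$ that avoids the $a_j$.
\item \textbf{RH-$Y$2} \quad One positive turn about $a_j$ takes $Y$ to $YM_j$.
\item \textbf{RH-$Y$3} \quad Near $a_j$ we have $Y(z)C_j=U_j(t)\,t^{k_j}t^{E_j}$, with $U_j$ holomorphic and invertible at $t=0$.
\item \textbf{RH-$Y$4} \quad $Y(z)=I+O(z^{-1})$ as $z\to\infty$.
\end{itemize}

For $A=Y'Y^{-1}$, condition \textbf{RH-$Y$3} gives
\begin{equation}\label{localform}
t\,U_j^{-1}(AU_j-U_j')=k_j+t^{k_j}E_jt^{-k_j}.
\end{equation}
If $k$ is dominant, the right-hand side is holomorphic and upper triangular. A solution $Y$ then satisfies a Fuchsian system with exponents
\[
\beta=k+\rho .
\]
Since $k_{ji}=\lfloor\re\beta_{ji}\rfloor$, the offset $k$ is dominant whenever $\re\beta$ is. We shall use two classical theorems.

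\begin{theorem}[Levelt \cite{Le}; see \cite{AB}]\label{Levelt}
If $\chi$ is realizable, there are frames and an offset $k$, with $\re\beta$ dominant, for which \textbf{RH-$Y(k)$} is solvable.
\end{theorem}

This is usually stated with $k$ dominant. To order $\re\beta$ as well, multiply $C_j$ on the right by a block diagonal matrix that commutes with $k_j$ and reorders the eigenvalues in the corresponding diagonal blocks of $E_j$.

\begin{theorem}[Plemelj, Birkhoff--Grothendieck; see \cite{AB}]\label{BG}
For any frames and any offset, there are integers $\mu_1\ge\dots\ge\mu_n$ and a matrix $Y$ satisfying \textbf{RH-$Y$1} through \textbf{RH-$Y$3} such that $z^\mu Y(z)$ is holomorphic and invertible at $\infty$.
\end{theorem}

Finally we put semistability in coordinates. Let $F_{ji}$ be the span of the first $i$ columns of $C_j$. For a subspace $W\subset\C^n$ invariant under all $M_j$, and for any array $y$, set
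\[
I_j(W)=\{i:\ W\cap F_{ji}\ne W\cap F_{j,i-1}\},\qquad
y_j(W)=\sum_{i\in I_j(W)}y_{ji},\qquad y(W)=\sum_{j=1}^my_j(W).
\]
The number $\beta(W)$ is an integer, because $\prod_j\det(M_j|_W)=1$. Define
\begin{equation}\label{cone}
\mathscr C=\{y\in\R^{mn}:\ y\text{ is dominant},\ \ y(\C^n)=0,\ \ y(W)\le0\text{ for all invariant }W\}.
\end{equation}
There are only finitely many possible index sets, so $\mathscr C$ is a rational polyhedral cone. We call $k$ \emph{admissible} if $\re\beta\in\mathscr C$.

\section{Main Results}

The method comes from the work of Gharakhloo and Its \cite{GI} on Toeplitz+Hankel determinants. They reach a Riemann--Hilbert problem with new offsets from one that is already solved. The two solutions differ by a rational left factor, and this factor is found from a finite linear system, provided a certain determinant is not zero. For differential systems such factors are the Schlesinger transformations \cite{JM}.

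Two obstacles arise in our setting. No solved problem is given to start from, and the non-vanishing of at least one of infinitely many determinants is the very point at issue. We remove the first obstacle by adding a bounded number of apparent singularities, chosen so that the enlarged problem is solvable for \emph{all} admissible offsets. The rational factors then move one point of a fixed affine space along an orbit of commuting injective rational maps. The problem \textbf{RH-$Y(k)$} is unsolvable exactly when the corresponding point of the orbit lies on a certain hypersurface. We remove the second obstacle by showing that an orbit which stays on this hypersurface long enough stays on it forever.

Put
\begin{equation}\label{K}
d=mn^4,\qquad K=K(n,m)=2^{(3d)^{d+3}}.
\end{equation}
The following statement, proved in \S\ref{sec proof1}, is the basis for the rest.

\begin{theorem}\label{thm dense}
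Fix $\chi$ and frames $C_1,\dots,C_m$. Suppose that \textbf{RH-$Y(k^*)$} is solvable for one admissible offset $k^*$. Then for every admissible offset $k$ there is an admissible offset $k'$, with $|k'-k|\le K/2$, for which \textbf{RH-$Y(k')$} is solvable.
\end{theorem}

In \S\ref{sec proof2} we deduce the bound on the exponents and the criterion.

\begin{theorem}\label{thm bound}
Every realizable representation is the monodromy of a system \eqref{Fuchs} all of whose exponents satisfy $|\re\beta_{ji}|\le K(n,m)$.
\end{theorem}

The bound depends neither on $\chi$ nor on the positions of the poles.

\begin{theorem}\label{thm crit}
Let $X'=A(z)X$ be a regular system with singular points among $a_1,\dots,a_m$ and monodromy $\chi$. Normalize its fundamental matrix by $X(\infty)=I$. Let $\nu\ge0$ be an integer such that $X^{-1}=O(|z-a_j|^{-\nu})$ as $z\to a_j$ off $\Gamma$, for every $j$.
\begin{itemize}
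\item[(a)] The representation $\chi$ is realizable if and only if there are constant matrices $A_j$ and $R_{ju}$ such that
\begin{equation}\label{criterion}
R'+RA=\sum_{j=1}^m\frac{A_j}{z-a_j}\,R,\qquad
R(z)=I+\sum_{j=1}^m\sum_{u=1}^{K+\nu}\frac{R_{ju}}{(z-a_j)^u}.
\end{equation}
\item[(b)] Fix $n$, $m$, $\nu$ and a bound on the orders of the poles of $A$. Then realizability is equivalent to a finite Boolean combination of polynomial equations over $\Z$ in the $a_j$ and the partial fraction coefficients of $A$. This combination can be computed.
\item[(c)] There is an algorithm that takes algebraic numbers $a_j$ and a regular system with entries in $\overline{\mathbb Q}(z)$, of any dimension, and decides whether its monodromy is realizable. If it is, the algorithm returns a Fuchsian system and the gauge transformation.
\end{itemize}
\end{theorem}

Large exponents cannot be avoided. In \S\ref{sec proof3} we show that no bound polynomial in $n$ holds, even for three poles.

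\begin{theorem}\label{thm lower}
Let $m=3$ and $n=6\ell$. There is a system \eqref{Fuchs}, with residues over $\mathbb Q(\ic)$, such that every Fuchsian system with the same poles and monodromy has two exponents at $a_1$ whose real parts differ by at least $2^{\ell-2}$.
\end{theorem}

\begin{remark}
By Plemelj's theorem, parts (a) and (b) of Theorem \ref{thm crit} cover every representation. However, the passage from the matrices $M_j$ to a regular system is transcendental, and we do not claim an algorithm whose input is the $M_j$. We also do not determine the optimal bound in Theorem \ref{thm bound}, which lies between simply and doubly exponential.
\end{remark}

\begin{remark}
Several ingredients are borrowed. Lemma \ref{lem cone} is standard in integer programming \cite{Sch}. Lemma \ref{lem index} is essentially due to Bolibruch \cite{AB,B02}, as is the use of single Jordan blocks to force equal exponents in \S\ref{sec proof3}. The counting of components in \S\ref{sec zero} follows the pattern of zero estimates on algebraic groups \cite{MW} and of bounds for chains of polynomial ideals \cite{NY}. We include the proofs in the form needed here.
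\end{remark}

\section{Proof of Theorem \ref{thm dense}}\label{sec proof1}

The frames $C_1,\dots,C_m$ are fixed throughout this section. Put
\[
N=mn,\qquad h=N!,\qquad L=\tfrac12n(n-1)(m-2),\qquad S=\mathscr C\cap\Z^N .
\]
Let $S_J$ be the set of sums of at most $J$ elements of $S$, each of norm at most $h$. In particular $S_0=\{0\}$.

\subsection{Admissible offsets}

\begin{lemma}\label{lem cone}
We have $S=\bigcup_JS_J$. If an admissible offset exists, there is one with $|\re\beta|\le h$. If $k$ and $k^*$ are admissible, then $k+S$ consists of admissible offsets and meets $k^*+S$.
\end{lemma}

\begin{proof}
Let $y\in\mathscr C$, and intersect $\mathscr C$ with a closed orthant containing $y$. The result is a pointed cone, defined by inequalities with coefficients $0,\pm1$. By Cramer's rule, its extreme rays are spanned by integer vectors of norm at most $(N-1)!$. By Carath\'eodory's theorem, $y=\sum\lambda_ir_i$ with $\lambda_i\ge0$ and at most $N$ such vectors $r_i$. Thus
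\[
y=\sum\lfloor\lambda_i\rfloor r_i+y_0,\qquad y_0\in\mathscr C,\quad |y_0|\le h .
\]
Taking $y\in S$ gives the first claim, and taking $y=\re\beta$ gives the second.

Offsets in $k+S$ are admissible because $\mathscr C$ is a convex cone. The vector $k-k^*=\re\beta-\re\beta^*$ lies in the linear span of $\mathscr C$. If $s$ is a sufficiently large multiple of an integer vector in the relative interior of $\mathscr C$, then $k-k^*+s\in S$. Hence $k+s\in k^*+S$.
\end{proof}

\begin{lemma}\label{lem index}
Suppose that $\re\beta$ is dominant.
\begin{itemize}
\item[(a)] If \textbf{RH-$Y(k)$} is solvable, then $k$ is admissible.
\item[(b)] If $k$ is admissible, the integers of Theorem \ref{BG} satisfy $\sum\mu_i=0$ and $\sum|\mu_i|\le2L$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Y$ satisfy \textbf{RH-$Y$1} through \textbf{RH-$Y$3}, and let $W\neq0$ be invariant. Let $w(z)$ be the vector of maximal minors of $Y(z)\Omega$, where the columns of $\Omega$ form a basis of $W$. We claim that
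\begin{equation}\label{minors}
w(z)\prod_{j=1}^m(z-a_j)^{-\beta_j(W)}\quad\text{is entire and nowhere zero.}
\end{equation}
Only the points $a_j$ need checking. A change of basis multiplies $w$ by a constant. So we may take $\Omega=C_j\Omega_j$, where the last nonzero entries of the columns of $\Omega_j$ equal $1$ and occupy the positions $i\in I_j(W)$ in increasing order. Then $E_j\Omega_j=\Omega_jE$, where $E$ is triangular with diagonal $(\rho_{ji})_{i\in I_j(W)}$. Hence $Y\Omega=U_jt^{k_j}\Omega_jt^{E}$. As $k_j$ is dominant, every maximal minor of $t^{k_j}\Omega_j$ is $O(t^{k_j(W)})$, and the minor in the rows $I_j(W)$ equals $t^{k_j(W)}$. Since $U_j(0)$ is invertible, \eqref{minors} follows.

(a) Here $w$ has a finite nonzero limit at $\infty$. The entire function in \eqref{minors} is then of exact order $z^{-\beta(W)}$, so $\beta(W)\le0$. For $W=\C^n$ it is a scalar polynomial without zeros, so $\beta(\C^n)=0$.

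(b) Take $Y$ from Theorem \ref{BG}. The case $W=\C^n$ of \eqref{minors} gives $\sum\mu_i=-\beta(\C^n)=0$. The finite poles of $A=Y'Y^{-1}$ are simple and lie among the $a_j$. At infinity, $\mu/z+z^\mu Az^{-\mu}=O(z^{-2})$. Hence, for $i\ne l$, the function $A_{il}\prod_j(z-a_j)$ is a polynomial of degree at most $m-2-\mu_i+\mu_l$.

Suppose that $\mu_q-\mu_{q+1}>m-2$ for some $q$. Then $A_{il}=0$ for $i\le q<l$, so the first $q$ rows of $Y$ satisfy a closed system. Their common kernel is therefore a constant invariant subspace $W$ of dimension $n-q$. For this $W$, the only nonzero component of $w$ comes from the last $n-q$ rows. It has exact order $z^{-\mu_{q+1}-\dots-\mu_n}$ at infinity, because $z^\mu Y\Omega$ has full rank there. Now \eqref{minors} gives $\beta(W)=-\sum_{i>q}\mu_i>0$, contrary to admissibility. So all gaps are at most $m-2$, and $|\mu_i|\le(n-1)(m-2)$.
\end{proof}

\subsection{The rational factor}\label{sec factor}

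Put $p=m+2L$, so that $p\le mn^2$. Fix distinct auxiliary points $a_{m+1},\dots,a_p\in\C\setminus\Gamma$. Arrays indexed by $j\le m$ are extended by zero to $j\le p$. Define $\eps\in\Z^{pn}$ by
\[
\eps_j=\begin{cases}0,&j\le m,\\ (1,0,\dots,0),&m<j\le m+L,\\ (0,\dots,0,-1),&m+L<j\le p.\end{cases}
\]

Let $\mathbb A$ be the affine space of tuples $x=(G_j,B_j)_{j=1}^p$, where $G_j$ is lower triangular with unit diagonal and $B_j$ is upper triangular. Its dimension is $pn^2\le d$. To $x$ we attach
\[
A(z)=\sum_{j=1}^p\frac{G_jB_jG_j^{-1}}{z-a_j},
\]
with no condition on the sum of the residues. Let $b_{j1},\dots,b_{jn}$ be the diagonal entries of $B_j$, and set
\[
\mathscr D=\{x\in\mathbb A:\ b_{ji}-b_{jl}+u\ne0\ \text{ for all } j\le m,\ i<l,\ u=1,2,\dots\}.
\]
This is the complement of a locally finite union of hyperplanes. It contains every point whose exponents at $a_1,\dots,a_m$ have dominant real parts, whether or not they are resonant.

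A \emph{triangularizer} of $x$ at $a_j$ is a formal matrix power series $H(t)$ such that $G_j^{-1}H(0)$ is invertible and upper triangular. For $j\le m$ we also require that the power series
\[
\mathcal B(t)=t\,H^{-1}(AH-H')
\]
be upper triangular. For every $j$, the matrix $\mathcal B(0)$ is upper triangular with the same diagonal as $B_j$.

\begin{lemma}\label{lem tri}
Every $x\in\mathscr D$ has a triangularizer at each $a_j$. Two of them differ by a right factor $V(t)$ such that $V(0)$ is invertible and upper triangular. If $j\le m$, the whole series $V(t)$ is upper triangular.

One can choose $H_j=\sum_u H_{ju}(x)t^u$ with the following property. For each integer $\sigma\ge1$ there is a polynomial $P_j(x)$, without zeros in $\mathscr D$, such that $P_jH_{ju}$ is polynomial in $x$ of degree at most $8n^2\sigma^2$ for $0\le u\le2\sigma$.
\end{lemma}

\begin{proof}
For $j>m$ take $H_j=G_j$ and $P_j=1$. Now let $j\le m$ and drop the index $j$. Write $tG^{-1}AG=B+\sum_{u\ge1}\mathcal A_ut^u$. Each $\mathcal A_u$ is polynomial in $x$, of degree at most $2n+1$. We look for $H=G\mathcal N$, where $\mathcal N=I+\sum_{u\ge1}\mathcal N_ut^u$ with strictly lower triangular $\mathcal N_u$, such that $\mathcal B=B+\sum_{u\ge1}\mathcal B_ut^u$ is upper triangular. The equations are
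\begin{equation}\label{recursion}
[B,\mathcal N_u]-u\mathcal N_u-\mathcal B_u=\mathcal F_u,\qquad
\mathcal F_u=-\mathcal A_u+\sum_{0<v<u}\big(\mathcal N_{u-v}\mathcal B_v-\mathcal A_v\mathcal N_{u-v}\big).
\end{equation}
The strictly lower part of \eqref{recursion} is a linear system for $\mathcal N_u$. Its determinant is $\pm\delta_u$, where $\delta_u=\prod_{i<l}(b_i-b_l+u)$, and this has no zeros in $\mathscr D$. The upper part then determines $\mathcal B_u$. So $\mathcal N$ exists and is unique.

If $H$ is any triangularizer, Gaussian elimination over $\C[[t]]$ gives $G^{-1}H=\mathcal N^\sharp V$. Here $\mathcal N^\sharp$ is lower triangular with unit diagonal, $\mathcal N^\sharp(0)=I$, and $V$ is invertible and upper triangular. Then $G\mathcal N^\sharp=HV^{-1}$ is a triangularizer too, so $\mathcal N^\sharp=\mathcal N$. This proves the first assertion.

For the degrees, let $\delta=\delta_1\cdots\delta_{2\sigma}$ and $\gamma=\deg\delta+2n+1$. As $\deg\delta=\sigma n(n-1)$, we have $\gamma\le2n^2\sigma$. Let $1\le u\le2\sigma$. By Cramer's rule, $\delta\mathcal N_u$ and $\delta\mathcal B_u$ are linear in $\mathcal F_u$, with polynomial coefficients of degree at most $\deg\delta$. It follows by induction that $\delta^{2u-1}\mathcal N_u$ and $\delta^{2u-1}\mathcal B_u$ are polynomial of degree at most $(2u-1)\gamma$. Indeed, the induction hypothesis makes $\delta^{2u-2}\mathcal F_u$ polynomial of degree at most $(2u-2)\gamma+2n+1$. With $P=\delta^{4\sigma}$, the degrees of $PG$ and $PG\mathcal N_u$ are at most $4\sigma\gamma\le8n^2\sigma^2$.
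\end{proof}

By a \emph{shift} we mean an element of $S$ or of $S+\eps$. Every shift is dominant, and its entries sum to zero. For $x\in\mathscr D$ and a shift $s$, consider the problem \textbf{RH-$R(x,s)$}.

\begin{itemize}
\item \textbf{RH-$R$1} \quad $R$ is a rational matrix function with poles only at $a_1,\dots,a_p$.
\item \textbf{RH-$R$2} \quad For each $j\le p$, the series $RH_jt^{-s_j}$ contains no negative powers of $t$.
\item \textbf{RH-$R$3} \quad $R(\infty)=I$.
\end{itemize}

The problem does not depend on the choice of triangularizers, because $t^{s_j}V^{\pm1}t^{-s_j}$ is a power series for each $V$ in Lemma \ref{lem tri}. For $j>m$ this uses the fact that the entries of $s_j$ differ by at most one.

\begin{lemma}\label{lem linear}
Let $s$ be a shift, and let $\sigma\ge\max(1,|s|)$ be an integer. There is a polynomial $\Delta_s$ on $\mathbb A$, of degree at most $8mn^5\sigma^3$, such that for $x\in\mathscr D$ the problem \textbf{RH-$R(x,s)$} is solvable if and only if $\Delta_s(x)\ne0$. In that case the solution is unique and is invertible away from the $a_j$, and each $RH_jt^{-s_j}$ is invertible at $t=0$. The coefficients of $R$ are rational in $x$ and regular on $\mathscr D\cap\{\Delta_s\neq0\}$.
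\end{lemma}

\begin{proof}
A solution must have the form
\[
R=I+\sum_{j=1}^p\sum_{u=1}^\sigma R_{ju}(z-a_j)^{-u}.
\]
Each row contains $pn\sigma$ unknowns. Condition \textbf{RH-$R$2} requires the coefficients of $t^v$, $-\sigma\le v<s_{ji}$, to vanish in the $i$-th column of $RH_j$. This gives $\sum_{j,i}(\sigma+s_{ji})=pn\sigma$ linear equations for each row, with the same square matrix for all rows. The coefficients of the equations at $a_j$ are linear forms in the entries of the $H_{ju}$ with $u<2\sigma$. Multiply these equations by $P_j$, and let $\Delta_s$ be the determinant of the resulting matrix. Its degree is at most $pn\sigma\cdot8n^2\sigma^2\le8mn^5\sigma^3$. If $\Delta_s(x)\ne0$, Cramer's rule gives a unique solution with the stated regularity.

Conversely, let $R$ be a solution. Then $\det R$ has order at least $\sum_is_{ji}$ at $a_j$, has no other poles, and equals $1$ at infinity. These lower bounds sum to zero, so
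\[
\det R=\prod_{j=1}^p(z-a_j)^{\sum_is_{ji}}.
\]
This proves the invertibility statements. If a row $r$ solves the homogeneous system, then $rR^{-1}=(rH_jt^{-s_j})(RH_jt^{-s_j})^{-1}$ has no poles and vanishes at infinity. Hence $r=0$, and so $\Delta_s(x)\ne0$.
\end{proof}

For $s\in S$ put $\tau_s=\Delta_{s+\eps}$, formed with $\sigma=|s+\eps|$. Lemma \ref{lem linear} gives
\begin{equation}\label{degree}
\deg\tau_s\le cJ^3\quad\text{for } s\in S_J,\ J\ge1,\qquad\text{where } c=8mn^5h^3 .
\end{equation}

We now let $S$ act on points. Let $s\in S$, and let $R$ solve \textbf{RH-$R(x,s)$}. Put
\[
\widetilde A=R'R^{-1}+RAR^{-1},\qquad \widetilde H_j=RH_jt^{-s_j}.
\]
A direct computation gives
\[
t\,\widetilde H_j^{-1}(\widetilde A\widetilde H_j-\widetilde H_j')=s_j+t^{s_j}\mathcal B_j(t)\,t^{-s_j},
\]
where $\mathcal B_j$ is the series attached to $H_j$. For $j\le m$ the right-hand side is an upper triangular power series whose constant term has diagonal $b_j+s_j$. For $j>m$ it equals $\mathcal B_j$. Thus $\widetilde A$ has only simple poles, located among the $a_j$, and it vanishes at infinity.

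Suppose in addition that all leading principal minors of all $\widetilde H_j(0)$ are nonzero. Let $\widetilde G_j$ be the lower triangular factor, with unit diagonal, in the Gauss decomposition of $\widetilde H_j(0)$. The residues of $\widetilde A$ then have the form $\widetilde G_j\widetilde B_j\widetilde G_j^{-1}$ with upper triangular $\widetilde B_j$. We define
\[
\Phi_s(x)=(\widetilde G_j,\widetilde B_j)_{j=1}^p .
\]
This point does not depend on the choice of the $H_j$. It lies in $\mathscr D$ because $s$ is dominant, and the $\widetilde H_j$ are triangularizers for it. The set $\mathscr D_s$ on which $\Phi_s$ is defined is obtained from $\mathscr D$ by removing an algebraic set. By Lemmas \ref{lem tri} and \ref{lem linear}, $\Phi_s$ is given by rational functions regular on $\mathscr D_s$.

\begin{lemma}\label{lem maps}
Let $s,s'\in S$ and $x\in\mathscr D_s$.
\begin{itemize}
\item[(a)] $\tau_{s'}(\Phi_s(x))=0$ if and only if $\tau_{s+s'}(x)=0$.
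\item[(b)] If $\Phi_s(x)\in\mathscr D_{s'}$, then $x\in\mathscr D_{s+s'}$ and $\Phi_{s'}(\Phi_s(x))=\Phi_{s+s'}(x)$.
\item[(c)] $\Phi_s$ is injective on $\mathscr D_s$.
\end{itemize}
\end{lemma}

\begin{proof}
For any shift $s''$ we have $R_1\widetilde H_jt^{-s''_j}=R_1RH_jt^{-s_j-s''_j}$. Hence $R_1$ solves \textbf{RH-$R(\Phi_s(x),s'')$} if and only if $R_1R$ solves \textbf{RH-$R(x,s+s'')$}. The choices $s''=s'+\eps$ and $s''=s'$ give (a) and (b).

For (c), suppose that $\Phi_s(x)=\Phi_s(x^\sharp)$, and mark the objects belonging to $x^\sharp$ with $\sharp$. The diagonals of $B_j$ and $B_j^\sharp$ agree. The rational matrix $\Theta=(R^\sharp)^{-1}R$ transforms $A$ into $A^\sharp$. By Lemma \ref{lem tri}, $\widetilde H_j=\widetilde H_j^\sharp V$. Hence the Laurent series $\Xi=(H_j^\sharp)^{-1}\Theta H_j$ satisfies
\[
\Xi=t^{-s_j}Vt^{s_j},\qquad t\,\Xi'=\mathcal B_j^\sharp\,\Xi-\Xi\,\mathcal B_j .
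\]
For $j>m$ we have $\Xi=V$. For $j\le m$, the series $\Xi$ is upper triangular and its diagonal has no pole. If $\Xi$ had a pole of order $u\ge1$, its leading coefficient $\Xi_{-u}$ would be strictly upper triangular and would satisfy
\[
\mathcal B_j^\sharp(0)\,\Xi_{-u}-\Xi_{-u}\,\mathcal B_j(0)+u\,\Xi_{-u}=0 .
\]
On strictly upper triangular matrices, the operator on the left has the eigenvalues $b_{ji}-b_{jl}+u$ with $i<l$. These are nonzero because $x\in\mathscr D$, a contradiction.

Thus $\Theta$ has no poles, so $\Theta=I$ and $A=A^\sharp$. Moreover, $\Xi(0)=H_j^\sharp(0)^{-1}H_j(0)$ is upper triangular, which forces $G_j=G_j^\sharp$. Hence $x=x^\sharp$.
\end{proof}

\subsection{An enlarged Riemann--Hilbert problem}

Given invertible matrices $C_{m+1},\dots,C_p$ and $Q$, consider the problem \textbf{RH-$Z(k)$}.

\begin{itemize}
\item \textbf{RH-$Z$1} \quad Away from the auxiliary points, $Z$ satisfies \textbf{RH-$Y$1} through \textbf{RH-$Y$3} with offset $k$.
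\item \textbf{RH-$Z$2} \quad Near $a_j$, $j>m$, we have $Z(z)C_j=U_j(t)\,t^{-\eps_j}$, with $U_j$ holomorphic and invertible at $t=0$.
\item \textbf{RH-$Z$3} \quad $Z(z)=Q+O(z^{-1})$ as $z\to\infty$.
\end{itemize}

\begin{lemma}\label{lem enlarged}
The matrices $C_{m+1},\dots,C_p$ and $Q$ can be chosen so that, for every admissible $k$, the problem \textbf{RH-$Z(k)$} has a solution $Z_k$ for which all leading principal minors of $U_1(0),\dots,U_p(0)$ are nonzero.
\end{lemma}

\begin{proof}
Fix an admissible $k$, and take $Y$ and $\mu$ from Theorem \ref{BG}. Up to a constant left factor, we seek $Z$ in the form $RY$. Here $R$ is rational, its finite poles are simple and lie at the auxiliary points, and $Rz^{-\mu}\to I$ at infinity. An entry in the $i$-th column of $R$ has $2L+\mu_i$ free coefficients, and this number is nonnegative by Lemma \ref{lem index}. So each row has $2Ln$ unknowns.

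We require the $i$-th column of $RYC_j$ to be $O(t^{-\eps_{ji}})$ for $j>m$. This imposes $\sum_{j>m}\sum_i(1-\eps_{ji})=2Ln$ linear equations on each row. As in Lemma \ref{lem linear}, any solution has $\det R=\prod_{j>m}(z-a_j)^{-\sum_i\eps_{ji}}$, so $RY$ has all the required invertibility properties. As in that lemma again, a solution exists if and only if the determinant of the linear system is nonzero. This determinant is a polynomial in the entries of $C_{m+1},\dots,C_p$.

The polynomial is not identically zero. By Lemma \ref{lem index}, the positive $\mu_i$ have sum at most $L$, and the negative ones have the opposite sum. We can therefore distribute the factors $(z-a_j)^{-1}$, $m<j\le m+L$, and $z-a_j$, $j>m+L$, among the entries of a diagonal matrix $R$ so that its $i$-th entry has degree $\mu_i$. Near $a_j$ we then have $R=D_j(t)\Pi_jt^{-\eps_j}\Pi_j^{-1}$, where $D_j$ is holomorphic and invertible and $\Pi_j$ is a permutation matrix. For $C_j=Y(a_j)^{-1}\Pi_j$, the matrix
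\[
RYC_jt^{\eps_j}=D_j\Pi_j\,t^{-\eps_j}\big(I+O(t)\big)t^{\eps_j}
\]
is holomorphic. So the linear system is solvable for this choice.

There are countably many offsets, and a complex affine space is not a countable union of proper algebraic subsets. Hence one choice of invertible $C_{m+1},\dots,C_p$ serves all admissible $k$. Finally, passing from $Q=I$ to a general $Q$ multiplies every $U_j(0)$ on the left by $Q$. The condition on the minors therefore excludes only countably many hypersurfaces of matrices $Q$.
\end{proof}

Fix such a choice. By \eqref{localform} and \textbf{RH-$Z$2}, the matrix $Z_k'Z_k^{-1}$ has at most simple poles at $a_1,\dots,a_p$. Its residue at $a_j$ becomes upper triangular after conjugation by $U_j(0)$. Taking $G_j$ to be the lower triangular Gauss factor of $U_j(0)$, we obtain a point $x_k\in\mathbb A$. For $j\le m$ the diagonal of $B_j$ is $\beta_j$, whose real part is dominant. Hence $x_k\in\mathscr D$, and the $U_j$ are triangularizers of $x_k$.

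\begin{lemma}\label{lem orbit}
Let $k$ be admissible and $s\in S$. Then $x_k\in\mathscr D_s$ and $\Phi_s(x_k)=x_{k+s}$. Moreover, \textbf{RH-$Y(k+s)$} is solvable if and only if $\tau_s(x_k)\ne0$.
\end{lemma}

\begin{proof}
The matrices $Z_k$ and $Z_{k+s}$ have the same monodromy, so $R=Z_{k+s}Z_k^{-1}$ is single-valued. If $\widetilde U_j$ are the local factors of $Z_{k+s}$, then $RU_jt^{-s_j}=\widetilde U_j$ for all $j\le p$. Thus $R$ is rational and solves \textbf{RH-$R(x_k,s)$}. Together with the condition on the minors, this gives the first assertion.

In the same way, comparison of the local forms shows that $R$ solves \textbf{RH-$R(x_k,s+\eps)$} if and only if $Q^{-1}RZ_k$ solves \textbf{RH-$Y(k+s)$}. Here the shift $\eps$ removes the auxiliary singularities, and invertibility is supplied by Lemma \ref{lem linear}. That lemma now gives the second assertion.
\end{proof}

\subsection{The zero estimate}\label{sec zero}

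Let $\mathfrak V$ be the set of irreducible algebraic subsets of $\mathbb A$ that contain $x_k$ for at least one admissible $k$. Let $\mathscr V\in\mathfrak V$ and $s\in S$. By Lemma \ref{lem orbit}, $\mathscr V$ meets $\mathscr D_s$. So $\mathscr V\setminus\mathscr D_s$ is a locally finite union of proper subvarieties, and $\mathscr V\cap\mathscr D_s$ is open and dense in $\mathscr V$ for the Euclidean topology. Define
\[
s\cdot\mathscr V=\text{the Zariski closure of }\Phi_s(\mathscr V\cap\mathscr D_s).
\]
This variety belongs to $\mathfrak V$. It has the same dimension as $\mathscr V$, because $\Phi_s$ is rational and injective. A small neighborhood of a point $x_k$ in $\mathscr V$ is Zariski dense in $\mathscr V$. Applying Lemma \ref{lem maps}(b) on it gives $s'\cdot(s\cdot\mathscr V)=(s+s')\cdot\mathscr V$. We shall also need the implication
\begin{equation}\label{pullback}
x\in\mathscr D_s,\quad\Phi_s(x)\in s\cdot\mathscr V\qquad\Longrightarrow\qquad x\in\mathscr V .
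\end{equation}
To prove it, recall that a constructible set has the same Euclidean and Zariski closures. By Chevalley's theorem and the density noted above, $\Phi_s(\mathscr V\cap\mathscr D_s)$ is therefore dense in $s\cdot\mathscr V$ for the Euclidean topology. By invariance of domain, $\Phi_s$ is a homeomorphism of $\mathscr D_s$ onto an open subset of $\mathbb A$. Hence $x$ is a limit of points of $\mathscr V$, which proves \eqref{pullback}. In particular, the map $\mathscr V\mapsto s\cdot\mathscr V$ is injective on $\mathfrak V$.

For $J\ge1$ put
\[
\mathscr Z_J=\{x\in\mathbb A:\ \tau_s(x)=0\text{ for all }s\in S_J\}.
\]
B\'ezout's inequality \cite{He} says that any family of polynomials of degree at most $D\ge1$, in at most $d$ variables, defines a set with at most $D^d$ irreducible components. By \eqref{degree}, $\mathscr Z_J$ has at most $(cJ^3)^d$ components. Define
\[
J_0=1,\qquad J_{i+1}=J_i+(cJ_i^3)^d,\qquad T=J_{d+1}.
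\]

\begin{lemma}\label{lem zero}
Let $k$ be admissible, and suppose that \textbf{RH-$Y(k+s)$} is unsolvable for all $s\in S_T$. Then \textbf{RH-$Y(k^*)$} is unsolvable for every admissible $k^*$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem orbit}, $x_{k+s}\in\mathscr Z_J$ whenever $1\le J\le T$ and $s\in S_{T-J}$. Let $e(J)$ be the largest dimension of a component of $\mathscr Z_J$ that contains one of these points. The function $e$ is non-increasing and takes values in $\{0,\dots,d\}$. Hence there is $i\le d$ with $e(J_i)=e(J_{i+1})$. Write
\[
J=J_i,\qquad J'=J_{i+1},\qquad \Lambda=J'-J=(cJ^3)^d .
\]
Choose a component $\mathscr V$ of $\mathscr Z_{J'}$ of dimension $e(J')$ that contains a point $x_{k+s_0}$ with $s_0\in S_{T-J'}$.

Let $s\in S_\Lambda$. For $s'\in S_J$ the polynomial $\tau_{s+s'}$ vanishes on $\mathscr V$. So Lemma \ref{lem maps}(a) gives $s\cdot\mathscr V\subset\mathscr Z_J$. The variety $s\cdot\mathscr V$ contains $x_{k+s_0+s}$, where $s_0+s\in S_{T-J}$, and its dimension is $e(J)$. By the definition of $e(J)$, it is a component of $\mathscr Z_J$.

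Consider the increasing sequence of nonempty sets
\[
\mathfrak O_q=\{s\cdot\mathscr V:\ s\in S_q\},\qquad q=0,1,\dots,\Lambda .
\]
They consist of components of $\mathscr Z_J$, so each has at most $\Lambda$ elements. Therefore $\mathfrak O_q=\mathfrak O_{q+1}$ for some $q<\Lambda$; call this set $\mathfrak O$. It is mapped into itself by every element of $S_1$, and hence by every element of $S$. Since $\mathfrak O$ is finite and the maps are injective, every element of $S$ permutes $\mathfrak O$.

Now let $k^*$ be admissible. By Lemma \ref{lem cone} there are $s,s'\in S$ with $k^*+s=k+s_0+s'$. Choose $\mathscr V^*\in\mathfrak O$ with $s\cdot\mathscr V^*=s'\cdot\mathscr V$. Then
\[
\Phi_s(x_{k^*})=x_{k+s_0+s'}\in s\cdot\mathscr V^* ,
\]
and \eqref{pullback} gives $x_{k^*}\in\mathscr V^*\subset\mathscr Z_J$. Thus $\tau_0(x_{k^*})=0$, and \textbf{RH-$Y(k^*)$} is unsolvable by Lemma \ref{lem orbit}.
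\end{proof}

Under the hypothesis of Theorem \ref{thm dense}, Lemma \ref{lem zero} provides $s\in S_T$ for which \textbf{RH-$Y(k+s)$} is solvable. We have $|s|\le hT\le cT/2$, so it remains to estimate $cT$. The recursion gives
\[
cJ_{i+1}\le2c^{d+1}J_i^{3d}\le(cJ_i)^{3d},\qquad\text{and so}\qquad cT\le c^{(3d)^{d+1}}.
\]
Since $N\le d/8$ and $d\ge48$, we have $\log_2c\le\log_2(8d^2)+3N^2\le d^2$. Hence $cT\le K$. This completes the proof of Theorem \ref{thm dense}. \qed

\section{Proofs of Theorems \ref{thm bound} and \ref{thm crit}}\label{sec proof2}

\subsection{The bound on the exponents}

Let $\chi$ be realizable. Theorem \ref{Levelt} and Lemma \ref{lem index}(a) give frames and an admissible $k^*$ for which \textbf{RH-$Y(k^*)$} is solvable. For the same frames, Lemma \ref{lem cone} gives an admissible $k$ with $|k+\re\rho|\le h\le K/2$. By Theorem \ref{thm dense}, \textbf{RH-$Y(k')$} is solvable for an admissible $k'$ with $|k'-k|\le K/2$. The solution satisfies a Fuchsian system with monodromy $\chi$ and exponents $k'+\rho$. This proves Theorem \ref{thm bound}. \qed

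\subsection{The criterion}

Let $M_j$ be the monodromy matrices of $X$. If $\chi$ is realizable, take the solution $Y$ just constructed. Its offset has entries at least $-K$, so $Y=O(|t|^{-K}|\log t|^n)$ near each $a_j$. The ratio $R=YX^{-1}$ is single-valued, is holomorphic away from the $a_j$, and equals $I$ at infinity. Near $a_j$ it is $O(|t|^{-K-\nu}|\log t|^n)$. Hence it has the form given in \eqref{criterion}, and the differential equation for $R$ follows from those for $X$ and $Y$.

Conversely, suppose that \eqref{criterion} holds. Then $Y=RX$ satisfies $Y'=\sum_jA_j(z-a_j)^{-1}Y$ and $Y=I+O(z^{-1})$ at infinity. So $Y$ is a fundamental matrix, and $Y'Y^{-1}=O(z^{-2})$ gives $\sum_jA_j=0$. Its monodromy is that of $X$. This proves (a).

After denominators are cleared, \eqref{criterion} becomes a finite system of equations of degree at most two in the entries of the $A_j$ and $R_{ju}$. Its coefficients are integer polynomials in the $a_j$ and the partial fraction coefficients of $A$. Effective quantifier elimination over algebraically closed fields \cite{He} gives (b).

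For (c) we must first compute $\nu$. Moser's algorithm \cite{Mo} finds, at each $a_j$, a meromorphic matrix $P_j$ such that $P_jX$ satisfies a system with at most a simple pole at $a_j$. Let $\nu'$ be an integer exceeding the norm of the residue of that system, and let $\nu''\ge0$ bound the order of the pole of $P_j$. Then $X^{-1}=(P_jX)^{-1}P_j=O(|t|^{-\nu'-\nu''})$, and we take for $\nu$ the largest of the numbers $\nu'+\nu''$. Elimination now decides whether \eqref{criterion} has a solution, and finds an algebraic one if it does. This proves Theorem \ref{thm crit}. \qed

\section{Proof of Theorem \ref{thm lower}}\label{sec proof3}

Put $\xi_q=2^{q-1}(\tfrac12+\ic)$. The numbers $0,\xi_1,\xi_2,\dots$ are pairwise incongruent modulo $\Z$. List the $3\ell$ triples
\begin{equation}\label{triples}
(\xi_q,\,0,\,-\xi_q),\qquad(0,\,\xi_q,\,-\xi_q),\qquad(\xi_q,\,\xi_q,\,-\xi_{q+1}),\qquad q=1,\dots,\ell,
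\end{equation}
and then list them again in reverse order. Denote the $v$-th triple of the full list by $(\lambda_{1v},\lambda_{2v},\lambda_{3v})$, for $1\le v\le n$. Each triple has sum zero. Let $\mathcal J$ be the matrix with ones on the superdiagonal and zeros elsewhere, and take
\[
A_1=\diag(\lambda_{1v})+\mathcal J,\qquad A_2=\diag(\lambda_{2v})+\mathcal J,\qquad A_3=\diag(\lambda_{3v})-2\mathcal J .
\]

The solution of \eqref{Fuchs} with $Y(\infty)=I$ is upper triangular. Hence $M_j$ is upper triangular with diagonal $(e^{2\pi\ic\lambda_{jv}})_v$, and the span $W_v$ of the first $v$ coordinate vectors is invariant. Each $A_j$ has one Jordan block for each eigenvalue, since its superdiagonal has no zeros. Distinct eigenvalues of $A_j$ are incongruent modulo $\Z$. So $M_j$ is conjugate to $e^{2\pi\ic A_j}$, and it also has one Jordan block for each eigenvalue.

Consider any Fuchsian system with this monodromy. Levelt's construction (Theorem \ref{Levelt}), applied to this system, gives frames in which its exponents $\beta$ have dominant real part. By Lemma \ref{lem index}(a),
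\begin{equation}\label{ineq}
\beta(W_v)\le0\quad(1\le v\le n),\qquad\beta(\C^n)=0 .
\end{equation}

Fix $j$ and an eigenvalue $\alpha$ of $M_j$. Its multiplicity is even, say $2g$. Let $i_1<\dots<i_{2g}$ be the indices $i$ with $e^{2\pi\ic\beta_{ji}}=\alpha$. The successive differences $\beta_{ji_r}-\beta_{ji_{r+1}}$ are nonnegative integers. Every $M_j$-invariant subspace is the direct sum of its intersections with the generalized eigenspaces, and each generalized eigenspace has exactly one invariant subspace of each dimension. Consequently, if $\alpha$ has multiplicity $w$ on an invariant subspace $W$, then $I_j(W)$ contains $i_1,\dots,i_w$ and none of $i_{w+1},\dots,i_{2g}$.

For $W=W_{n/2}$ we always have $w=g$. Hence \eqref{ineq} gives
\[
0\ge2\beta(W_{n/2})-\beta(\C^n)=\sum_{j,\alpha}\ \sum_{r=1}^{g}\big(\beta_{ji_r}-\beta_{ji_{r+g}}\big).
\]
All terms on the right are nonnegative, so they all vanish. By monotonicity, the $2g$ exponents belonging to $\alpha$ coincide. Write $\varphi_j(\lambda)$ for the common value of the exponents at $a_j$ that are congruent to $\lambda$ modulo $\Z$.

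Put $\eta_v=\sum_j\varphi_j(\lambda_{jv})$, so that $\beta(W_v)=\eta_1+\dots+\eta_v$. The sequence $\eta_v$ is symmetric under reversal and has sum zero. Therefore $\beta(W_{n-v})=-\beta(W_v)$, and \eqref{ineq} forces $\eta_v=0$ for all $v$. For the triples \eqref{triples}, this says that for $1\le q\le\ell$
\begin{align*}
\varphi_1(\xi_q)+\varphi_2(0)+\varphi_3(-\xi_q)&=0,\\
\varphi_1(0)+\varphi_2(\xi_q)+\varphi_3(-\xi_q)&=0,\\
\varphi_1(\xi_q)+\varphi_2(\xi_q)+\varphi_3(-\xi_{q+1})&=0 .
\end{align*}
Let $\psi_q=\varphi_1(\xi_q)-\varphi_1(0)$. The first two equations give $\varphi_2(\xi_q)-\varphi_2(0)=\psi_q$. For $q<\ell$, comparing the third equation with the first one at $q+1$ gives $\psi_{q+1}=2\psi_q$. Since $\psi_1\in\tfrac12+\ic+\Z$, we conclude that
\[
|\re\psi_\ell|=2^{\ell-1}|\re\psi_1|\ge2^{\ell-2}.
\]
As $\psi_\ell$ is a difference of two exponents at $a_1$, Theorem \ref{thm lower} follows. \qed

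\end{document}
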